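\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\TL}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Read}{\mathrm{Read}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}

\title{$(1+\eps)$-Approximate Shortest Paths in Near-Quadratic Time\\ for All Pairs a Constant Distance Apart}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gupta (FOCS 2025) computes, in $\TL(n^2)$ time, 2-approximate distances for all vertex pairs that are $\Omega(\log\log n)$ apart in an undirected, unweighted graph. Gupta and Shandilya lowered this threshold to a constant. We show that the factor 2 can be replaced by any constant larger than 1. For every $\eps>0$ there is a constant $\beta$ such that $(1+\eps)$-approximate distances for all pairs at least $\beta$ apart can be found in $\TL(n^2)$ time with high probability. Earlier algorithms with this guarantee need $n^{2+\Omega(1)}$ time. The result extends to weighted graphs, with the threshold measured in units of the heaviest edge of the shortest path.

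The main tool is a matrix multiplication algorithm. For every $x>0$ there is a $\delta>0$ such that any $n\times n^{1-x}$ matrix with $n^{1+\delta}$ nonzero entries can be multiplied by a dense $n^{1-x}\times n$ matrix in $\TL(n^2)$ time. The proof uses no known bound on matrix multiplication exponents.
\end{abstract}

\section{Introduction}

Consider an undirected graph $G=(V,E)$ on $n$ vertices, unweighted for now, and write $|st|$ for the distance between $s$ and $t$. Exact all-pairs shortest paths (APSP) takes $\TL(n^\omega)$ time \cite{Sei95}, and the best announced bound is $\omega\le 9/4$ \cite{OAI26}. The output has only $n^2$ entries. A long line of work therefore asks how accurately distances can be estimated in $\TL(n^2)$ time, where $\TL$ hides polylogarithmic factors. We call the estimates $est(s,t)$ an \emph{$(\alpha,\beta)$-approximation} if all pairs satisfy
\[
|st|\le est(s,t)\le \alpha|st|+\beta .
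\]

Building on Aingworth, Chekuri, Indyk and Motwani \cite{ACIM99}, Dor, Halperin and Zwick \cite{DHZ00} obtained a $(1,O(\log n))$-approximation in $\TL(n^2)$ time. They also proved that any factor below 2 for \emph{all} pairs is as hard as Boolean matrix multiplication. Much of the later work aimed at the factor 2. A $(2,1)$-approximation can be found in $\TL(n^2)$ time \cite{BK10,BerK07}. The time for a $(2,0)$-approximation fell to $\TL(n^{9/4})$ \cite{Rod23} and then to $O(n^{2.032})$ \cite{DFK24,SY24}. With the new bounds for rectangular matrix multiplication \cite{Uzn26}, it is $n^{2+o(1)}$ \cite{SS26}. In $\TL(n^2)$ time, Gupta \cite{Gup25} achieved the factor 2 for pairs $\Omega(\log\log n)$ apart, and Gupta and Shandilya \cite{GS26} achieved it for pairs at least 906 apart.

The hardness of factors below 2, however, comes from pairs at distance two. Once a constant threshold is allowed, it gives no reason to stop at 2. Near-additive spanners \cite{EP04,Elk05,EN16} yield a $(1+\eps,\beta)$-approximation in $O(n^{2+\rho})$ time for any $\rho>0$, but their $\beta$ tends to infinity as $\rho$ tends to zero. The faster algorithms for factors below 2 in \cite{DFK24,SY24} also have exponents above 2 when $\beta$ is a constant. Table~\ref{tab:results} summarises the situation, which leaves the following question.

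\begin{quote}\itshape
What is the best factor achievable in $\TL(n^2)$ time for all pairs that are at least a constant distance apart?
\end{quote}

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Running time & Bound on $est(s,t)$ & Pairs covered & Reference\\
\midrule
$\TL(n^2)$ & $|st|+O(\log n)$ & all & \cite{DHZ00}\\
$\TL(n^2)$ & $2|st|+1$ & all & \cite{BK10,BerK07}\\
$\TL(n^2)$ & $2|st|$ & $|st|=\Omega(\log\log n)$ & \cite{Gup25}\\
$\TL(n^2)$ & $2|st|$ & $|st|\ge 906$ & \cite{GS26}\\
$n^{2+o(1)}$ & $2|st|$ & all & \cite{SS26}\\
$O(n^{2+\rho})$ & $(1+\eps)|st|$ & $|st|\ge\beta(\eps,\rho)$ & \cite{Elk05,EN16}\\
\midrule
$\TL(n^2)$ & $(1+\eps)|st|$ & $|st|\ge\beta(\eps)$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\caption{Approximate APSP in undirected, unweighted graphs.}
\label{tab:results}
\end{table}

We show that every factor above 1 is achievable.

\begin{theorem}\label{thm:main}
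For every constant $\eps>0$ there are a constant $\beta$ and a randomized $\TL(n^2)$ time algorithm that, with high probability, finds $(1+\eps)$-approximate distances for all pairs at least $\beta$ apart in an undirected, unweighted graph. Over all pairs, its output is a $(1+\eps,2\beta)$-approximation.
\end{theorem}

We prove a more general statement. In a weighted graph, let $W(s,t)$ be the largest edge weight on a shortest path from $s$ to $t$. Any shortest path may be chosen.

\begin{theorem}\label{thm:weighted}
For every constant $\eps>0$ there are a constant $\beta$ and a randomized $\TL(n^2)$ time algorithm for undirected graphs with polynomially bounded positive integer weights such that, with high probability, all pairs satisfy
\[
|st|\le est(s,t)\le (1+\eps)|st|+2\beta\, W(s,t).
\]
Moreover, $est(s,t)\le(1+\eps)|st|$ whenever $|st|\ge\beta\, W(s,t)$.
\end{theorem}

For comparison, Baswana and Kavitha \cite{BK10} obtain $2|st|+W(s,t)$ in the same time. We reduce Theorem~\ref{thm:weighted} to products of a sparse matrix with a dense one, and we compute these products in time nearly linear in the size of their output.

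\begin{theorem}\label{thm:product}
For every constant $x\in(0,1)$ there is a constant $\delta=\delta(x)>0$ with the following property. Let $m\le n^{1-x}$, let $X$ be an $n\times m$ matrix with at most $n^{1+\delta}$ nonzero entries, and let $Y$ be an $m\times n$ matrix. If the entries are polynomially bounded integers, then $XY$ can be computed in $\TL(n^2)$ time with high probability.
\end{theorem}

The nonzero entries may lie anywhere. The direct method takes $n^{2+\delta}$ time, and dense multiplication is known to take $n^{2+o(1)}$ time only for $x\ge 1/2$ \cite{Uzn26}. We need the theorem for arbitrarily small $x$.

A threshold that grows with $1/\eps$ is to be expected in Theorem~\ref{thm:main}. The reduction of \cite{DHZ00} turns the entries of a Boolean product into distances that are either 2 or at least 4. Attaching a path of length $\beta$ to each source shows that a threshold $\beta<2/\eps-2$ would give Boolean matrix multiplication in $\TL(n^2)$ time. Our $\beta$ is far from this bound: it is a tower of exponentials of height $O(1/\eps)$. Also, unlike the algorithm of \cite{Gup25}, ours is algebraic.

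\subsection{Other related results}

\begin{enumerate}
\item \emph{Weighted graphs.} Cohen and Zwick \cite{CZ01} compute a 3-approximation in $\TL(n^2)$ time, and Zhou \cite{Zho26} computes a 2-approximation in $O(n^{2.117})$ time. Elkin, Gitlitz and Neiman \cite{EGN19} study the guarantee $(1+\eps)|st|+\beta W(s,t)$. Theorem~\ref{thm:weighted} gives no improvement for pairs whose distance is dominated by one edge.

\item \emph{Selected entries of a matrix product.} Multiplying a sparse matrix by a dense one is the transpose of computing selected entries of a product. Alman and Vassilevska Williams \cite{AV26} obtained polynomial savings for the latter problem when the product is thin; see also \cite{KL26}. Their result was extended to inner dimension slightly above the square root of the outer dimension \cite{DS26}. From this work we take the idea of splitting a product into a shared part and a small part paid for entry by entry. Our regime needs a different identity, since the inner dimension is $n$ and only $n^{1+\delta}$ entries are selected.

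\item \emph{Sources of the ingredients.} Decoding a low-degree polynomial along a line goes back to \cite{BF90}. Reading a character from a coset is how matching vector codes are decoded \cite{Efr12}. Downloading barely more than one decodes is a familiar goal in private information retrieval and secret sharing \cite{FIKW22}. Our choice of frequencies uses convexity in the manner of Behrend \cite{Beh46}. Section~\ref{sec:dense} is a variant of classical rectangular matrix multiplication \cite{Sch81,Cop82,LR83}, written with zero patterns in an abelian group as in \cite{CKSU05}. Up to a factor $n^{o(1)}$, its conclusion also follows from \cite{Uzn26}.
\end{enumerate}

\section{Preliminaries}

We use a word RAM with $O(\log n)$-bit words and assume that $n$ exceeds a suitable constant. Graphs are simple, and $|st|_H$ is the distance in a graph $H$. \emph{With high probability} means with probability at least $1-n^{-C}$ for any desired constant $C$. We write $[P]$ for the indicator of a statement $P$.

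The next two lemmas are standard. The second is a form of the near-additive emulator of \cite{EP04,TZ06,EGN19}. We prove both in the appendix, because we need their running times on dense graphs.

\begin{lemma}[Nearest vertices]\label{lem:nearest}
In a weighted graph with $m$ edges, we can list for every vertex, together with exact distances,
\begin{enumerate}[label=(\alph*),noitemsep]
\item its $\kappa$ nearest vertices, in $\TL(n^2+n\kappa^2)$ time;
\item its $\kappa$ nearest members of a given set, in $\TL(\kappa(m+n))$ time.
\end{enumerate}
If fewer than $\kappa$ candidates are reachable, all of them are listed.
\end{lemma}

\begin{lemma}[Emulator]\label{lem:emulator}
For all constants $x,\eps\in(0,1]$ there is a constant $C\ge1$ with the following property. Given a graph whose edge weights are at most $W$, we can build in $\TL(n^2)$ time a weighted graph $H$ on the same vertices with $\TL(n^{1+x})$ edges such that, with high probability, all pairs satisfy
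\[
|st|\le |st|_H\le(1+\eps)|st|+CW .
\]
\end{lemma}

\subsection{Algebraic notation}

We compute in a prime field $\F_q$ with $q=n^{\Theta(1)}$. If a constant $p$ divides $q-1$, we fix a primitive $p$-th root of unity in $\F_q$ and write $\chi(t)$ for its $t$-th power, $t\in\Z_p$. The Fourier transform on $\Z_p^v$ then takes $\TL(p^v)$ time, one coordinate at a time. So does a multiplication in the group algebra $\F_q[\Z_p^v]$.

\begin{definition}[Centres and lines]\label{def:lines}
Let $d\ge2$ be a constant. Put
\[
h=\lfloor q/d\rfloor,\qquad \cS=\{0,\dots,h-1\}^d\subseteq\F_q^d,\qquad S=h^d,\qquad b=q^{d-1}.
\]
The points of $\cS$ are called \emph{centres}. For a centre $\sigma$ and each of the $b$ vectors $j\in\F_q^{d-1}$, define the punctured line
\[
L_{\sigma,j}=\{\sigma+\lambda\cdot(1,j):\lambda\in\F_q\setminus\{0\}\}.
\]
\end{definition}

For large $q$ we have $b\le S\le q^d=O(S)$. The lines with a given centre $\sigma$ are disjoint, and we can find the one that contains a given point, if any, in $O(1)$ field operations.

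\begin{lemma}[Reading the centre of a line]\label{lem:read}
There are linear functionals $\Read_\sigma$, $\sigma\in\cS$, on functions $P:\F_q^d\to\F_q$ such that
\[
\Read_{\sigma'}(\mathbf 1_{L_{\sigma,j}})=[\sigma=\sigma']\qquad\text{for all }\sigma,\sigma',j.
\]
Given $P$, all $S$ values $\Read_\sigma(P)$ can be computed in $\TL(q^d)$ time.
\end{lemma}

\begin{proof}
Let $\phi_\sigma$ be the polynomial of degree less than $h$ in each variable that is 1 at $\sigma$ and 0 at the other centres. Define $\Read_\sigma(P)=-\sum_{\zeta}\phi_\sigma(\zeta)P(\zeta)$. The total degree of $\phi_{\sigma'}$ is at most $q-2$, so its sum over a full line is zero. Its sum over $L_{\sigma,j}$ is therefore $-\phi_{\sigma'}(\sigma)$, which gives the identity.

The polynomial $\phi_\sigma$ is a product of univariate Lagrange polynomials $l_s$, $0\le s<h$, so we can treat one coordinate at a time. Let $M(z)=\prod_{s<h}(z-s)$. We have $l_s(z)=[z=s]$ for $z<h$, and $l_s(z)=M(z)/(M'(s)(z-s))$ for $h\le z<q$. Thus the sums $\sum_z l_s(z)P(z)$ for all $s$ need two diagonal scalings, whose entries are ratios of factorials, and one convolution. This takes $\TL(q)$ time.
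\end{proof}

\section{Overview}

Distances from a set of about $n^{1-x}$ \emph{pivots} are cheap. We can afford to run Dijkstra's algorithm from each pivot in an emulator with $n^{1+x}$ edges, and the additive error is constant if $x$ is. The difficulty is to pass from the pivots to all $n$ sources. Suppose that each source $s$ has a list of pivots, and that one of them lies near the shortest path from $s$ to $t$. Scanning the list for every pair exceeds our budget as soon as lists have polynomial size. Theorem~\ref{thm:product} performs all these scans in $\TL(n^2)$ time, provided that the lists have size at most $n^{\delta(x)}$.

\subsection{Finding short lists}

Cut the shortest path into at most $k=O(1/\eps)$ pieces, and look at balls of radius about $|st|/k$ around the cut points. While these balls have size at most $n^{x'}$, the source can guess the next cut point, with about $n^{kx'}$ guesses in total. Once a ball has size more than $n^{x}$, it contains a pivot. We are done if the ball size jumps from below $n^{x'}$ to above $n^{x}$ in one step, where $kx'<\delta(x)$.

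No fixed pair $(x,x')$ works for all paths. We therefore use $k+2$ rapidly decreasing exponents. The path has only $k$ pieces, so two consecutive thresholds are first crossed at the same cut point. This argument works however small $\delta(x)$ is.

\subsection{Multiplying with errors of low rank}

Consider the product of an $a\times b$ matrix and a $b\times c$ matrix, where $c\le a$ and $b$ is almost as large as $a$. An exact algorithm with $O(ac)$ multiplications is not known for our shapes. We give an algorithm with $O(ac)$ multiplications that is \emph{almost} correct. Each entry of the left matrix should act as a linear map of rank $c$, and the map that it actually induces differs from the right one by a map of rank about $c/b^{\eta}$. For a dense matrix, repairing all these errors would be too expensive. For a sparse matrix, we repair only the errors of the nonzero entries.

The algorithm is indexed by pairs $(\xi,\zeta)\in\Z_p^v\times\F_q^d$. We split the $c$ columns among the centres. For each centre, a row of the left matrix is a coset in $\Z_p^v$ and a column of it is a line in $\F_q^d$. On the product of this coset and this line, the data of the centre fills a constant fraction of the frequencies. The data of all other centres together is squeezed into a polynomially small fraction. That small fraction is the error.

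\section{Organisation of the paper}

Section~\ref{sec:dense} shows how to apply a small dense matrix to many vectors, which we need for the repairs. Section~\ref{sec:identity} builds the almost correct algorithm. Section~\ref{sec:product} combines the two and proves Theorem~\ref{thm:product}. Section~\ref{sec:apsp} proves Theorems~\ref{thm:main} and~\ref{thm:weighted}. It uses only Lemmas~\ref{lem:nearest} and~\ref{lem:emulator} and Theorem~\ref{thm:product}, so it can be read first. Auxiliary symbols are local to each section.

\section{Applying a small dense matrix to many vectors}\label{sec:dense}

\begin{lemma}\label{lem:dense}
For every constant $\theta\in(0,1/4]$ there are integers $p$ and $K\ge2$, depending only on $\theta$, with the following property. Let $q\equiv1\pmod p$ be a prime with $N^{\Omega(1)}\le q\le N^\theta$, and let $c\ge N^K$. Then, for every $Q$, an $N\times Q$ matrix $X$ and a $Q\times c$ matrix $Y$ over $\F_q$ can be multiplied in time
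\[
\TL\big((N+QN^{4\theta})\,c\big).
\]
\end{lemma}

\begin{proof}
Choose $g\ge2$ so large that $p=\lceil 4g/\theta\rceil$ satisfies $g^{1-\theta}/2\ge p^{1-2\theta}$, and put $K=g+1$. Let $k$ be the least integer with $p^k\ge2N$. Use Definition~\ref{def:lines} with the largest $d$ for which $q^d\le N^{1-2\theta}$. Then $2\le d=O(1)$, $S\le N^{1-2\theta}$ and $b\ge N^{1-4\theta}$.

Assign to each centre a word in $\{1,\dots,g\}^k$ so that any two words differ in at least $\theta k$ places. This can be done greedily. Each chosen word rules out at most $2^kg^{\theta k}$ words, and $(g^{1-\theta}/2)^k\ge S$.

View the elements of $\mathcal G=\Z_p^{gk}$ as arrays with $k$ rows of $g$ cells. The word of $\sigma$ marks one cell in each row. For $i\in\Z_p^k$ and $f\in\Z_p^{(g-1)k}$, let $\langle i,f\rangle_\sigma$ be the array that has $i$ in the marked cells and $f$ in the others. Call $i$ or $f$ \emph{good} if it has fewer than $\theta k/2$ zeros. A random $i$ or $f$ has at most $\theta k/4$ zeros in expectation, so at least half of each kind are good.

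We first treat one block. Its $N$ rows are indexed by distinct good vectors $i$. Its middle index $j$ takes $b$ values. Its columns are indexed by the pairs $(\sigma,f)$ with $f$ good, and we let $c'$ be their number. Write the basis elements of $\F_q[\mathcal G]$ as $z^u$. For each $\zeta\in\F_q^d$, form
\[
X_\zeta=\sum_{\sigma,j:\ \zeta\in L_{\sigma,j}}\ \sum_i X[i,j]\,z^{\langle i,0\rangle_\sigma},
\qquad
Y_\zeta=\sum_{\sigma,j:\ \zeta\in L_{\sigma,j}}\ \sum_{f\text{ good}} Y[j,(\sigma,f)]\,z^{\langle 0,f\rangle_\sigma}.
\]
We claim that
\begin{equation}\label{eq:dense}
(XY)[i,(\sigma,f)]=\Read_\sigma\big(\zeta\mapsto\text{coefficient of }z^{\langle i,f\rangle_\sigma}\text{ in }X_\zeta Y_\zeta\big).
\end{equation}
Take a term of $X_\zeta$ with centre $\sigma_1$ and a term of $Y_\zeta$ with centre $\sigma_2$. There are two cases.
\begin{enumerate}
\item $\sigma_1\ne\sigma_2$. The exponent of the product is zero in every cell marked by $\sigma_2$ and not by $\sigma_1$. There are at least $\theta k$ such cells. The array $\langle i,f\rangle_\sigma$ has fewer than $\theta k$ zeros, so this product does not contribute.
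\item $\sigma_1=\sigma_2$. The lines of one centre are disjoint, so both terms have the same $j$. As a function of $\zeta$, their product is a multiple of $\mathbf 1_{L_{\sigma_1,j}}$. By Lemma~\ref{lem:read}, it contributes only when $\sigma_1=\sigma$. The exponent then determines $i$ and $f$, and the contribution is $X[i,j]\,Y[j,(\sigma,f)]$.
\end{enumerate}
Summing over $j$ proves \eqref{eq:dense}.

Since $S,N\le p^k$, each of $X_\zeta$ and $Y_\zeta$ is a sum of at most $|\mathcal G|$ terms. Forming them, multiplying them and applying Lemma~\ref{lem:read} to every coefficient takes $\TL(|\mathcal G|q^d)=\TL(Nc')$ time in total. Also $c'\le|\mathcal G|=O(N^g)\le c$. The whole product splits into $\lceil Q/b\rceil\lceil c/c'\rceil$ blocks, so it takes $\TL(Nc(1+Q/b))$ time. This bound also covers the $\TL(N^2)$ time for choosing the words.
\end{proof}

\section{An almost correct multiplication algorithm}\label{sec:identity}

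Let $e_{ij}$ be the $a\times b$ matrix with a single 1, in position $(i,j)$. Let $\circ$ denote the pointwise product. This section proves the following lemma.

\begin{lemma}\label{lem:identity}
For every constant $\theta\in(0,1/2]$ there are integers $g,p$ and a constant $\eta\in(0,1]$ with the following property. Let $d\ge g$ be a constant, let $q\equiv1\pmod p$ be a large prime, and put $b=q^{d-1}$. Then there are integers $a,c,\rho$ with $b\le a\le b^{1+\theta}$ and $1\le c\le a$, a set $\Omega$, vectors $\Lambda_{ij}\in\F_q^\Omega$, and linear maps
\[
\Enc:\F_q^{b\times c}\to\F_q^\Omega,\quad \Dec:\F_q^\Omega\to\F_q^{a\times c},\quad
V_{ij}:\F_q^{b\times c}\to\F_q^\rho,\quad U_{ij}:\F_q^\rho\to\F_q^{a\times c},
\]
such that for all $i,j$ and all $y\in\F_q^{b\times c}$,
\begin{equation}\label{eq:identity}
e_{ij}\,y=\Dec\big(\Lambda_{ij}\circ\Enc(y)\big)+U_{ij}V_{ij}\,y .
\end{equation}
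Furthermore:
\begin{enumerate}[label=(P\arabic*),noitemsep]
\item\label{p:size} $|\Omega|=O(ac)$, and $\Enc$ and $\Dec$ can be applied in $\TL(ac)$ time;
\item\label{p:support} each $\Lambda_{ij}$ has $O(qc)$ nonzero entries;
\item\label{p:rank} $\rho=O(qc\,b^{-\eta})$.
\end{enumerate}
All these objects can be built in $\TL(b^{12})$ time with high probability.
\end{lemma}

The hidden constants depend on $d$, but $\eta$ does not. We will later take $d$ so large that the factors $q=b^{1/(d-1)}$ are harmless.

\subsection{Part 1: Choose the frequencies}

Fix $g\ge3$ with $g/(g-2)<1+\theta$. Then fix $r$ so large that $p=gr+1$ satisfies
\begin{equation}\label{eq:r}
(r/72)^g\ge p^{g-1}.
\end{equation}
Put $\eta=1/(8r^4g\ln p)$. Take the centres and lines of Definition~\ref{def:lines}. Let $k$ be the least integer with $p^{(g-2)k}\ge4S$, and put $v=gk$.

Split the $v$ coordinates into $k$ groups of size $g$, and let $\pi:\Z_p^v\to\Z_p^k$ sum each group. Each centre $\sigma$ will get a permutation $R_\sigma$ of the coordinates. We write $\pi_\sigma(u)=\pi(R_\sigma u)$.

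\begin{lemma}\label{lem:freq}
There are permutations $R_\sigma$, a set $B\subseteq\Z_p^k$, a set $\mathcal C\subseteq\cS\times\Z_p^k$, and vectors $u_{\sigma,f}\in\Z_p^v$ for $(\sigma,f)\in\mathcal C$, such that
\begin{enumerate}[label=(F\arabic*),noitemsep]
\item\label{f:size} $|B|\le p^kS^{-\eta}$ and $|\mathcal C|\ge Sp^k/4$;
\item\label{f:own} $\pi_\sigma(u_{\sigma,f})=f$;
\item\label{f:other} $\pi_{\sigma'}(u_{\sigma,f})\in B$ for every centre $\sigma'\neq\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Z_p$ with $\{0,\dots,gr\}$. For $u\in\{0,\dots,r\}^v$, the group sums do not wrap around. For $f\in\Z_p^k$, let $\bar f\in\mathbb R^v$ have the value $f_l/g$ throughout the $l$-th group, and put $w(f)=\|\bar f\|^2=\sum_l f_l^2/g$. If $\pi(u)=f$, then $u-\bar f$ sums to zero on each group. Hence
\begin{equation}\label{eq:pyth}
\|u\|^2=w(f)+\|u-\bar f\|^2 .
\end{equation}
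Let $u(f)$ be obtained by rounding the entries of $\bar f$ up or down so that $\pi(u(f))=f$. Within a group its entries take two consecutive values, so $\|u(f)-\bar f\|^2\le v/4$.

For uniform $f$, the value $w(f)$ is a sum of $k$ independent terms in $[0,gr^2]$. Let $\mu$ be its mean, and define
\[
B=\{f: w(f)<\mu-v/4\}.
\]
Hoeffding's inequality gives $|B|/p^k\le\exp(-k/(8r^4))$. This is at most $S^{-\eta}$, because $p^{gk}\ge S$.

Call $f$ \emph{typical} if $w(f)\le\mu+v/4$ and no value occurs more than $3v/r$ times in $u(f)$. A given value can occur in the $l$-th group for at most $2g-1$ choices of $f_l$, that is, with probability below $2/r$. So Hoeffding's inequality shows that, for large $k$, at least $3/4$ of all $f$ are typical.

Fix a typical $f$. The number of distinct rearrangements of $u(f)$ is at least
\[
\frac{(v/e)^v}{(3v/r)^v}\ge (r/9)^v .
\]
We now count the rearrangements $u$ for which $f'=\pi(u)$ lies outside $B$. By \eqref{eq:pyth}, we have $\|u\|^2=\|u(f)\|^2\le\mu+v/2$. Since $w(f')\ge\mu-v/4$, a second use of \eqref{eq:pyth} gives $\|u-\bar{f'}\|^2\le v$. For a fixed $f'$, the number of integer vectors with this property is at most
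\[
\sum_{u\in\Z^v}e^{\,v-\|u-\bar{f'}\|^2}\le\big(e(1+\sqrt\pi)\big)^v\le 8^v ,
\]
where $\sqrt\pi$ is the Gaussian integral. There are $p^k$ choices of $f'$. By \eqref{eq:r}, a uniformly random rearrangement $u$ of $u(f)$ therefore satisfies
\begin{equation}\label{eq:escape}
\Pr[\pi(u)\notin B]\le p^k(72/r)^{gk}\le p^{-(g-2)k}\le\frac1{4S}.
\end{equation}

Choose the permutations $R_\sigma$ independently and uniformly, and put $u_{\sigma,f}=R_\sigma^{-1}u(f)$. This gives \ref{f:own}. Let $\mathcal C$ be the set of all pairs $(\sigma,f)$ that satisfy \ref{f:other}. For $\sigma'\ne\sigma$, the vector $R_{\sigma'}u_{\sigma,f}$ is a uniformly random rearrangement of $u(f)$. By \eqref{eq:escape} and a union bound, a pair with typical $f$ lies in $\mathcal C$ with probability at least $3/4$. Thus $\mathbb E|\mathcal C|\ge Sp^k/2$. As $|\mathcal C|\le Sp^k$, we get $|\mathcal C|\ge Sp^k/4$ with probability at least $1/3$. We check this directly and repeat if necessary.
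\end{proof}

\subsection{Part 2: Define the maps}

Put $a=p^{v-k}$, $c=|\mathcal C|$ and $\Omega=\Z_p^v\times\F_q^d$. The choice of $k$ gives $c\le Sp^k\le a$ and $b\le S\le a$. It also gives $a=O(S^{(g-1)/(g-2)})$. Since $S\le q^d\le b^{g/(g-1)}$, we have $a=O(b^{g/(g-2)})\le b^{1+\theta}$.

The $c$ columns are indexed by $\mathcal C$, and the $b$ values of $j$ index the lines of a centre. The transpose $\pi_\sigma^\top:\Z_p^k\to\Z_p^v$ is injective, so its image has $a$ cosets. Number them as
\[
\Gamma_{\sigma,i}=\{\xi_{\sigma,i}+\pi_\sigma^\top\tau:\tau\in\Z_p^k\},\qquad i=1,\dots,a .
\]
On such a coset, the character with frequency $u$ becomes a multiple of the character with frequency $\pi_\sigma(u)$:
\begin{equation}\label{eq:restrict}
\chi\big(u\cdot(\xi_{\sigma,i}+\pi_\sigma^\top\tau)\big)=\chi(u\cdot\xi_{\sigma,i})\;\chi(\pi_\sigma(u)\cdot\tau).
\end{equation}
Define
\begin{align*}
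\Enc(y)(\xi,\zeta)&=\sum_{(\sigma,f)\in\mathcal C}\ \sum_{j}\ [\zeta\in L_{\sigma,j}]\;y[j,(\sigma,f)]\;\chi(u_{\sigma,f}\cdot\xi),\\
\Lambda_{ij}(\xi,\zeta)&=\sum_{\sigma\in\cS}\ [\xi\in\Gamma_{\sigma,i}]\,[\zeta\in L_{\sigma,j}],\\
\Dec(P)[i,(\sigma,f)]&=p^{-k}\sum_{\xi\in\Gamma_{\sigma,i}}\chi(-u_{\sigma,f}\cdot\xi)\;\Read_\sigma\big(P(\xi,\cdot)\big).
\end{align*}

By \ref{f:size}, $|\Omega|=ap^kq^d=O(ac)$. To compute $\Enc$, we handle each $\zeta$ by writing at most $c$ coefficients and applying one Fourier transform on $\Z_p^v$. To compute $\Dec$, we first apply Lemma~\ref{lem:read} for each $\xi$. By \eqref{eq:restrict} and \ref{f:own}, one Fourier transform on $\Z_p^k$ and a rescaling then finish each pair $(\sigma,i)$. Both maps take $\TL(|\Omega|)$ time, which proves \ref{p:size}. The vector $\Lambda_{ij}$ has at most $Sp^kq\le4qc$ nonzero entries, which proves \ref{p:support}.

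\subsection{Part 3: Bound the rank of the error}

Fix $i$ and $j$. For each centre $\sigma$, restrict $\Enc(y)$ to $\Gamma_{\sigma,i}\times L_{\sigma,j}$ and extend it by zero. Write the result as $P_\sigma+P'_\sigma$, where $P_\sigma$ collects the terms with centre $\sigma$ and $P'_\sigma$ collects the other terms. Then
\[
\Lambda_{ij}\circ\Enc(y)=\sum_\sigma P_\sigma+\sum_\sigma P'_\sigma .
\]

\emph{The first sum decodes to $e_{ij}y$.} The lines with centre $\sigma$ are disjoint, so
\[
P_\sigma(\xi,\zeta)=[\xi\in\Gamma_{\sigma,i}]\,[\zeta\in L_{\sigma,j}]\sum_{f:\,(\sigma,f)\in\mathcal C}y[j,(\sigma,f)]\,\chi(u_{\sigma,f}\cdot\xi).
\]
Consider the entry $\Dec(P_\sigma)[i',(\sigma',f')]$. By Lemma~\ref{lem:read}, it is zero unless $\sigma'=\sigma$. The cosets of one centre are disjoint, so it is also zero unless $i'=i$. In the remaining case, \eqref{eq:restrict}, \ref{f:own} and the orthogonality of the characters of $\Z_p^k$ show that it equals $y[j,(\sigma,f')]$. Summing over $\sigma$ copies row $j$ of $y$ into row $i$ and leaves the other rows zero.

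\emph{The second sum lies in a small space.} Fix $\zeta\in L_{\sigma,j}$. By \eqref{eq:restrict} and \ref{f:other}, the function $P'_\sigma(\cdot,\zeta)$ on $\Gamma_{\sigma,i}$ is a combination of the characters $\tau\mapsto\chi(f\cdot\tau)$ with $f\in B$. So $P'_\sigma$ lies in a space of dimension at most $q|B|$ that does not depend on $y$. Hence the linear map
\[
y\mapsto e_{ij}y-\Dec(\Lambda_{ij}\circ\Enc(y))=-\Dec\Big(\sum_\sigma P'_\sigma\Big)
\]
has rank at most $\rho:=Sq|B|\le4qc\,S^{-\eta}\le 4qc\,b^{-\eta}$. Factoring it as $U_{ij}V_{ij}$ proves \eqref{eq:identity} and \ref{p:rank}.

We find these factorisations by Gaussian elimination. There are at most $b^3$ pairs $(i,j)$, and each matrix has at most $b^3$ rows and columns. This takes $\TL(b^{12})$ time and dominates the rest of the construction. Lemma~\ref{lem:identity} follows. \qed

\section{Multiplying a sparse matrix by a dense matrix}\label{sec:product}

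We now prove Theorem~\ref{thm:product}. Choose the constants in the following order.
\begin{enumerate}[noitemsep]
\item Lemma~\ref{lem:identity} with $\theta=x/4$ gives $g$, $p$ and $\eta$.
\item Lemma~\ref{lem:dense} with $\theta=\eta/24$ gives a modulus $p'$ and an exponent $K\ge2$.
\item Put $\gamma=x/(8K)$, $\delta=\gamma\eta/4$ and $L=\lceil(1-x)/\gamma\rceil$.
\item Take an integer $d\ge g$ with $d-1\ge1/\delta$.
\end{enumerate}
Let $q\equiv1\pmod{pp'}$ be a prime between $n^{\gamma/(d-1)}$ and $2n^{\gamma/(d-1)}$. By the prime number theorem for arithmetic progressions, there are polynomially many such primes. A constant number of them determine $XY$ by the Chinese remainder theorem. So it suffices to compute $XY$ over $\F_q$.

Build the objects of Lemma~\ref{lem:identity}. We have $n^\gamma\le b=O(n^\gamma)$ and $\gamma\le x/16$, so this takes $\TL(n)$ time. Since $\gamma L\le1-3x/4$, we also have
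\begin{equation}\label{eq:params}
b^L\ge n^{1-x},\qquad c^L\le a^L=O(n^{1-x/2}),\qquad q^L=O(n^{\delta}).
\end{equation}
Pad with zeros so that the middle dimension is $b^L$, the number of rows of $X$ is a multiple of $a^L$, and the number of columns of $Y$ is a multiple of $c^L$. The last two numbers stay below $2n$.

\subsection{The recursion}

If the middle dimension is 1, we multiply directly. Otherwise, cut $X$ into $a\times b$ blocks $X^{IJ}$ and $Y$ into $b\times c$ blocks $Y^{JT}$. For each $o\in\Omega$, define smaller matrices by
\[
X_o[I,J]=\sum_{i,j}X^{IJ}[i,j]\,\Lambda_{ij}(o),\qquad Y_o[J,T]=\Enc(Y^{JT})(o).
\]
By \eqref{eq:identity} and linearity, block $(I,T)$ of $XY$ equals
\begin{equation}\label{eq:recursion}
\Dec\Big(\big((X_oY_o)[I,T]\big)_{o\in\Omega}\Big)\;+\;\sum_{J,i,j}X^{IJ}[i,j]\;U_{ij}V_{ij}\,Y^{JT}.
\end{equation}
The algorithm evaluates \eqref{eq:recursion} in three parts.
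\begin{description}
\item[Part 1.] Form all $X_o$, as lists of nonzero entries, and all $Y_o$. Multiply each pair recursively and apply $\Dec$.
\item[Part 2.] For each $J$, stack one copy of $V_{ij}$ for every nonzero entry $X^{IJ}[i,j]$. Apply the stacked matrix to the blocks $Y^{JT}$, viewed as vectors, for all $T$ at once.
\item[Part 3.] For each $I$, place side by side the matrices $X^{IJ}[i,j]\,U_{ij}$ for all nonzero entries $X^{IJ}[i,j]$. Apply the resulting matrix to the corresponding outputs of Part 2, for all $T$ at once. Add the result to that of Part 1.
\end{description}
Parts 2 and 3 use Lemma~\ref{lem:dense}.

\subsection{Running time}

Put $N=ac$, so that $b\le N\le b^3$. The recursion has constant depth $L$. By \ref{p:size}, there are $O(N^\ell)$ calls at depth $\ell$. Each has dimensions
\[
n_\ell=\Theta(n/a^\ell),\qquad m_\ell=b^{L-\ell},\qquad c_\ell=\Theta(n/c^\ell).
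\]
Let $E_\ell$ be the total number of nonzero entries in their left matrices, counted before equal positions are merged. From $b\le a$, \eqref{eq:params} and \ref{p:support}, we get
\begin{equation}\label{eq:totals}
N^\ell n_\ell c_\ell=O(n^2),\qquad N^\ell m_\ell c_\ell=O(a^Ln)=O(n^{2-x/2}),\qquad E_\ell=O\big(n^{1+\delta}(qc)^\ell\big).
\end{equation}
The calls at depth $L$ are outer products and take $\TL(n^2)$ time together. Now fix a depth $\ell<L$.

In Part 1, each call applies $\Enc$ to $m_{\ell+1}c_{\ell+1}$ blocks and $\Dec$ to $n_{\ell+1}c_{\ell+1}$ blocks, in $\TL(N)$ time per block. By \eqref{eq:totals}, the total is $\TL(n^2)$. Forming the lists for the $X_o$ takes $\TL(E_{\ell+1})=\TL(n^{2+2\delta-x/2})$ time, which is smaller.

For Parts 2 and 3, we check the hypotheses of Lemma~\ref{lem:dense}. We have $N^{\Omega(1)}\le q\le b^{\delta}\le N^{\eta/24}$. The number of vectors is $c_{\ell+1}=\Omega(n^{x/2})$, which exceeds $N^K=O(n^{3x/8})$. So the lemma applies, and its factor $N^{4\theta}$ is at most $b^{\eta/2}$.

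Suppose that a block column $J$ contains $e$ nonzero entries. Its matrix in Part 2 has $e\rho$ rows and $bc\le N$ columns. Taking $N$ rows at a time, we apply it in $\TL((N+e\rho)\,b^{\eta/2}c_{\ell+1})$ time. Suppose that a block row $I$ contains $e$ nonzero entries. Its matrix in Part 3 has $N$ rows and $e\rho$ columns, and we apply it in $\TL((N+e\rho\,b^{\eta/2})\,c_{\ell+1})$ time. Summing over all blocks and all calls at depth $\ell$ gives
\[
\TL\Big(N^{\ell+1}n_{\ell+1}c_{\ell+1}\;+\;N^{\ell+1}m_{\ell+1}c_{\ell+1}\,b^{\eta/2}\;+\;E_\ell\,\rho\,b^{\eta/2}c_{\ell+1}\Big).
\]
The first two terms are $O(n^2)$ by \eqref{eq:totals}, as $\gamma\eta\le x$. By \ref{p:rank}, \eqref{eq:params} and \eqref{eq:totals}, the third term is
\[
O\big(n^{2+\delta}\,q^{\ell+1}\,b^{-\eta/2}\big)=O\big(n^{2+2\delta-\gamma\eta/2}\big)=O(n^2).
\]
This proves Theorem~\ref{thm:product}. \qed

\section{The shortest paths algorithm}\label{sec:apsp}

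We may assume that $\eps\le1$. Put $k=\lceil16/\eps\rceil$. With $\delta(\cdot)$ from Theorem~\ref{thm:product}, define the constants
\[
x_0=\frac1{2k},\qquad x_{i+1}=\frac{\min\{x_i,\ \delta(x_i/2)\}}{2k}\quad(0\le i\le k).
\]
Let $C$ be the constant of Lemma~\ref{lem:emulator} for the exponent $x_k$ and the error parameter $1/(2k)$. We put $\beta=Ck$.

We initialise $est$ with the $\TL(n^2)$ time 3-approximation of Cohen and Zwick \cite{CZ01}. We then run the three parts below for each of the $O(\log n)$ powers of two $\Delta$ up to twice the largest possible distance. To \emph{offer} a value to a pair means to replace its estimate by that value if the value is smaller.

Fix $\Delta$ and put $\lambda=\Delta/k$. Let $G_\Delta$ consist of the edges of weight at most $\Delta/\beta=\lambda/C$. In Parts 1 to 3, all distances refer to $G_\Delta$.

\begin{definition}[Light and heavy vertices]
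Let $ball(y)$ be the set of vertices within distance $2\lambda$ of $y$. For $0\le i\le k+1$, the vertex $y$ is \emph{$i$-light} if $|ball(y)|\le n^{x_i}$, and \emph{$i$-heavy} otherwise.
\end{definition}

\begin{definition}[Light walks]
An \emph{$i$-walk} from $s$ is a sequence $s=y_0,y_1,\dots,y_j$ with $0\le j\le k$ such that, for every $r<j$, the vertex $y_r$ is $i$-light and $y_{r+1}\in ball(y_r)$. Its \emph{length} is the sum of the distances between consecutive vertices.
\end{definition}

An $i$-heavy vertex is also $(i+1)$-heavy. The last vertex of an $i$-walk may be heavy. At most $(k+1)n^{kx_i}$ different $i$-walks start at a given vertex.

\subsection{Part 1: Find the balls and the pivots}

Apply Lemma~\ref{lem:nearest}(a) with $\kappa=\lfloor n^{x_0}\rfloor+1$. This tells us, for every $i$, which vertices are $i$-light. It gives their entire balls with exact distances. For an $i$-heavy vertex, it gives more than $n^{x_i}$ vertices of the ball.

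For $0\le i\le k$, form $A_i$ by sampling each vertex with probability $\Theta(n^{-x_i}\log n)$. With high probability, $|A_i|=\TL(n^{1-x_i})\le n^{1-x_i/2}$, and every $i$-heavy vertex $y$ has a listed vertex of $ball(y)$ in $A_i$. Call one such vertex $pivot_i(y)$.

Finally, enumerate all $0$-walks. There are $O(n^{3/2})$ of them. Offer the length of each to its two endpoints.

\subsection{Part 2: Estimate the distances from the pivots}

Build the emulator $H$ of $G_\Delta$ from Lemma~\ref{lem:emulator}. It has $\TL(n^{1+x_k})$ edges. Run Dijkstra's algorithm in $H$ from each of the $\TL(n^{1-x_k})$ vertices of $A_0\cup\dots\cup A_k$. This takes $\TL(n^2)$ time.

\subsection{Part 3: Pass from the pivots to all sources}

Do the following for each $0\le i\le k$. Enumerate all $(i+1)$-walks that end at an $i$-heavy vertex. For such a walk from $s$ to $y$, record the pair $(s,pivot_i(y))$. Its value is the length of the walk plus the distance from $y$ to $pivot_i(y)$. Let $D_i[s,u]$ be the smallest value recorded for $(s,u)\in V\times A_i$, or $\infty$ if there is none. The number of walks, and hence of finite entries, is at most
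\[
(k+1)\,n^{1+kx_{i+1}}\le n^{1+\min\{1,\,\delta(x_i/2)\}}.
\]
For all integers $0\le\alpha,\alpha'\le k+4$, use Theorem~\ref{thm:product} with $x=x_i/2$ to multiply the 0/1 matrices
\[
X[s,u]=\big[\,D_i[s,u]\le\alpha\lambda\,\big],\qquad Y[u,t]=\big[\,|ut|_H\le\alpha'\lambda\,\big]\qquad(s,t\in V,\ u\in A_i).
\]
If $(XY)[s,t]\ne0$, offer $(\alpha+\alpha')\lambda$ to $(s,t)$. There are $O(k^3)$ products for each $\Delta$, so the whole algorithm takes $\TL(n^2)$ time.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:weighted}}

From now on, $|st|$ is again the distance in $G$. Distances in $G_\Delta$ and in $H$ are at least those in $G$. By the triangle inequality, every value offered to $(s,t)$ is therefore at least $|st|$.

\begin{lemma}\label{lem:stretch}
With high probability, every pair with $|st|\ge\beta\,W(s,t)$ is offered a value of at most $(1+\eps)|st|$.
\end{lemma}

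\begin{proof}
Take $\Delta$ with $\Delta/2<|st|\le\Delta$. Every edge of the shortest path has weight at most $\Delta/\beta\le\lambda$, so the path lies in $G_\Delta$. Put $z_0=s$. Let $z_{j+1}$ be the first vertex of the path at distance at least $\lambda$ beyond $z_j$, or $t$ if there is none. We obtain $z_0,\dots,z_J=t$ with $J\le k$ and $z_{j+1}\in ball(z_j)$.

If $z_0,\dots,z_{J-1}$ are all $0$-light, then this sequence is a $0$-walk, and Part 1 offers $|st|$.

Otherwise, for $0\le i\le k+1$, let $j_i$ be the least index for which $z_{j_i}$ is $i$-heavy. Then
\[
k> j_0\ge j_1\ge\dots\ge j_{k+1}\ge0,
\]
so $j_i=j_{i+1}$ for some $i\le k$. Put $z=z_{j_i}$ and $u=pivot_i(z)$. The vertex $z$ is $i$-heavy, and all earlier $z_j$ are $(i+1)$-light. Hence $z_0,\dots,z_{j_i}$ is one of the walks enumerated in Part 3, and
\[
D_i[s,u]\le|sz|+2\lambda .
\]
The distance from $u$ to $t$ in $G_\Delta$ is at most $|zt|+2\lambda\le2k\lambda$. Lemma~\ref{lem:emulator} gives
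\[
|ut|_H\le\Big(1+\frac1{2k}\Big)\big(|zt|+2\lambda\big)+C\cdot\frac{\lambda}{C}\le|zt|+4\lambda .
\]
Both bounds are at most $(k+4)\lambda$. Rounding each of them up to a multiple of $\lambda$ shows that Part 3 offers a value of at most
\[
|sz|+|zt|+8\lambda=|st|+\frac{8\Delta}{k}\le\Big(1+\frac{16}{k}\Big)|st|\le(1+\eps)|st|. \qedhere
\]
\end{proof}

If $|st|<\beta\,W(s,t)$, the initial estimate is already at most $3|st|\le|st|+2\beta\,W(s,t)$. This proves Theorem~\ref{thm:weighted}. Theorem~\ref{thm:main} is the case of unit weights. \qed

\medskip
The choices in Sections~\ref{sec:dense} to~\ref{sec:product} make $1/\delta(x)$ at most doubly exponential in a polynomial of $1/x$. We iterate this function $O(1/\eps)$ times, which gives the bound on $\beta$ stated in the introduction.

\appendix

\section{Proof of Lemma~\ref{lem:nearest}}

(a) Find the $\kappa$ lightest edges at each vertex. From each source, run Dijkstra's algorithm until $\kappa$ vertices are settled, scanning only these edges. Suppose that fewer than $\kappa$ vertices are settled and that a settled vertex has an unscanned edge. Then one of its $\kappa$ scanned edges leads to an unsettled vertex and is no heavier. So the unscanned edge is never needed. Each source takes $\TL(\kappa^2)$ time.

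(b) Run Dijkstra's algorithm on pairs (vertex, source), ordered by distance and then by the name of the source. Each vertex accepts and forwards only its first $\kappa$ distinct sources. If a source is among the first $\kappa$ for $v$, then it is among the first $\kappa$ for the predecessor of $v$ on a shortest path from that source. So the lists are correct. Each edge is scanned $O(\kappa)$ times. \qed

\section{Proof of Lemma~\ref{lem:emulator}}

We first remove most edges, following \cite{DHZ00}. Let $E_D$ contain the first $D$ edges in the adjacency list of every vertex, and put $D_0=\lceil\sqrt n\rceil$. For each $D=D_0,2D_0,4D_0,\dots$ below $n$, sample vertices with probability $\Theta(\log n/D)$. Compute a shortest path tree in $(V,E_{2D})$ from each sampled vertex. Let $G'$ be the union of $E_{D_0}$ and all these trees. It has $\TL(n^{3/2})$ edges and takes $\TL(n^2)$ time to build.

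Suppose that a shortest path from $s$ to $t$ is not contained in $E_{D_0}$. Then, for some $D$, it is contained in $E_{2D}$ but not in $E_D$. So one of its vertices has degree more than $D$. With high probability, an edge of $E_D$ joins this vertex to a vertex sampled for $D$. The tree of the sampled vertex shows that $|st|_{G'}\le|st|+2W$. For the rest of the proof, distances refer to $G'$.

Let $T\ge2$ be an integer with $1/T\le x$. Put $B_0=V$ and $B_T=\emptyset$. For $0<l<T$, obtain $B_l$ by keeping each vertex of $B_{l-1}$ with probability $n^{-1/T}$. For every vertex $v$ and every $l<T$, the graph $H$ joins $v$ to its $\kappa=\Theta(n^{1/T}\log n)$ nearest members of $B_l$, with the distances as weights. By Lemma~\ref{lem:nearest}(b), this takes $\TL(n^2)$ time. With high probability, the following holds for all $z$, all $l<T$ and all $y\in B_l$ reachable from $z$:
\begin{itemize}
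\item[$(*)$] If $y$ is not on the $l$-th list of $z$, then some vertex of $B_{l+1}$ is at least as close to $z$ as $y$ is.
\end{itemize}
For $l<T-1$, the reason is that a full list contains a vertex of $B_{l+1}$. For $l=T-1$, the reason is that $|B_{T-1}|\le\kappa$.

Put $M=12/\eps$ and $r_l=WM^l$. For a vertex $v$, let $l$ be the largest index such that $B_l$ has a vertex within distance $r_l$ of $v$. Let $y$ be the first vertex on the $l$-th list of $v$. Consider any $z$ within distance $r_{l+1}/3$ of $v$. Then $y$ is on the $l$-th list of $z$. Otherwise, $(*)$ gives a vertex of $B_{l+1}$ within distance $2r_{l+1}/3+r_l\le r_{l+1}$ of $v$, contrary to the choice of $l$. Going through $y$, we get
\[
|vz|_H\le|vz|_{G'}+2r_l .
\]
Now follow a shortest path of $G'$ from $s$ to $t$, always jumping from the current vertex $v$ to the farthest such $z$ on the path. Every jump except the last advances by more than $r_{l+1}/3-W\ge r_{l+1}/4$. Its error $2r_l$ is therefore at most $8/M\le\eps$ times its length. The last jump has error at most $2r_{T-1}$. Hence
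\[
|st|_H\le(1+\eps)\big(|st|_G+2W\big)+2M^{T-1}W,
\]
and we can take $C=4+2M^{T-1}$. Every edge of $H$ has the length of a path in $G$, which gives the lower bound. \qed

\end{document}
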